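# GLOBAL LINEARIZATION OF ANALYTIC PSEUDO-ROTATIONS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study real-analytic area-preserving diffeomorphisms of the sphere, the disc and the annulus that have the least possible number of periodic points. We show that, for an explicit dense set of irrational numbers $\alpha$, every such diffeomorphism with rotation number $\alpha$ is analytically conjugate to the rotation $R_\alpha$. No closeness to a rotation is assumed. Thus Birkhoff's rigidity conjecture, which is false in general, is true for these rotation numbers. We also prove that for every non-Brjuno rotation number the derivatives of the iterates grow at most like a power of the logarithm.

## Introduction

Let $S$ be the sphere, the closed disc or the closed annulus $\mathbb A=\mathbb T\times[0,1]$, where $\mathbb T=\mathbb R/\mathbb Z$. We give $S$ its standard area, normalized to be $1$, and its standard rotations $R_t$, $t\in\mathbb T$. Their common fixed points are called *poles*. In this paper a *pseudo-rotation* is a real-analytic area-preserving diffeomorphism of $S$, isotopic to the identity, which fixes the poles and has no other periodic point. It has an irrational rotation number $\alpha$.

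A conjecture going back to Birkhoff [Bi] says that a pseudo-rotation is conjugate to $R_\alpha$; see [H] and [FK2, Question 4]. Berger [Be1], [Be2] disproved it by examples with Liouville rotation numbers. It remains to decide for which $\alpha$ it is true. As far as we know, no such $\alpha$ has been found so far. The purpose of this paper is to exhibit a dense set of them.

Let $p_n/q_n$ be the convergents of $\alpha$, and put
$$b_n=\frac{\log q_{n+1}}{q_n},\qquad B_n=\sum_{k\ge n}b_k .$$
Recall that $\alpha$ is a Brjuno number if $B_0<\infty$. Let $\log^*q$ be the number of logarithms needed to bring $q$ below $1$. We use two classes of irrational numbers.

* $\alpha\in\mathcal T$ if $\liminf_n(\log q_n)^dB_n=0$ for every $d>0$.
* $\alpha\in\mathcal W$ if, for every $\varepsilon>0$, one has $b_n\ge e^{-\varepsilon\log^*q_n}$ for infinitely many $n$.

The class $\mathcal T$ consists of Brjuno numbers. It contains the Diophantine numbers and, more generally, Yoccoz's class $\mathcal H$, which governs the global linearization of analytic circle diffeomorphisms [Y]. The class $\mathcal W$ consists of Liouville numbers and contains all non-Brjuno numbers. The set $\mathcal T\cap\mathcal W$ is uncountable in every interval. See Section 7 for these facts.

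**Theorem A.** *If $\alpha\in\mathcal T\cap\mathcal W$, then every pseudo-rotation of $S$ with rotation number $\alpha$ is conjugate to $R_\alpha$ by a real-analytic area-preserving diffeomorphism.*

We call a pseudo-rotation with this property *linearizable*. Analyticity is essential here. For every Liouville $\alpha$, and so for every $\alpha$ in Theorem A, Fayad and Saprykina [FS] constructed weakly mixing $C^\infty$ limits of conjugates of $R_\alpha$.

In the non-Brjuno case we obtain a strong restriction on all possible counterexamples.

**Theorem B.** *There is an absolute constant $d$ with the following property. If $f$ is a pseudo-rotation with rotation number in $\mathcal W$, in particular if its rotation number is not Brjuno, then $\|f^j\|_{C^r}=O\big((\log j)^{dr}\big)$ as $j\to\infty$, for every $r\ge1$.*

Avila, Fayad, Le Calvez, Xu and Zhang [AFLXZ] proved a bound that is barely subexponential, and asked whether there is a polynomial one. Wang, Yu and Zhou [WYZ] recently showed that in class $C^\infty$ there is in general none.

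Theorem A follows from a criterion that involves only one convergent, and applies to Diophantine numbers as well. The *size* of $f$, defined in Section 1.2, is a bound for its analytic norm and for the inverse of its width of analyticity.

**Theorem C.** *There is an absolute constant $\kappa$ with the following property. Let $f$ be a pseudo-rotation of size $L$ with rotation number $\alpha\in\mathcal T$. If*
$$q_{n+1}\ge\Big(L\,q_n\max_{0\le j\le q_n}\|Df^j\|\Big)^{\kappa}\tag{0.1}$$
*for one index $n$, then $f$ is linearizable.*

**Corollary D.** *A pseudo-rotation $f$ with rotation number $\alpha\in\mathcal T$ is linearizable in each of the following cases:*

(i) *$f$ has size $L$, and $|\alpha-p/q|\le L^{-\kappa'q}$ for one rational number $p/q$, where $\kappa'$ is an absolute constant;*

(ii) *$f$ is $\varepsilon(w)$-close to a rotation in the norm $|\cdot|_w$ of Section 1.2, where $\varepsilon(w)>0$ does not depend on $\alpha$.*

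Herman [H] asked whether every pseudo-rotation with Diophantine rotation number is linearizable. By (i), for maps of a given size the answer is positive for all Diophantine numbers in an open dense subset of $\mathbb T$. We do not settle the question for all Diophantine numbers.

Our starting point was the work of Saprykina [S]. She carried out the Anosov–Katok construction [AK] in the analytic category on $\mathbb T^2$, for generic $\alpha$. She suggested that for Diophantine or Brjuno $\alpha$ a local rigidity should hold instead, and asked what happens near invariant curves and elliptic points. Our results give a global form of this rigidity on surfaces of genus zero. The proof does not apply to the torus.

Earlier linearization theorems were local or semi-local. Rüssmann's theorem [R] linearizes a pseudo-rotation with Brjuno rotation number near a pole. It gives a global conjugacy when $f$ lies in a neighborhood of $R_\alpha$ that depends on $\alpha$; see [AFLXZ]. The smooth Diophantine analogue is due to Herman [FK1]. A smooth version in a neighborhood independent of $\alpha$, due to Avila and Krikorian, is announced in [FK2]. Corollary D(ii) is its analytic counterpart. The known global results give convergence of a subsequence of iterates to the identity [AFLXZ], [WYZ], and smooth approximation by integrable maps for generic $\alpha$ [BZ].

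We rely on two estimates of [AFLXZ], stated in Section 1.3. The idea of using the first of them as an a priori bound for linearization is already present in the work of Avila and Krikorian. We also use classical averaging [N], [BG], and the argument of Birkhoff and Lewis [BL] for finding periodic points.

## 1. Definitions and plan of the proof

**1.1. Passing to the annulus.** Define $\varpi:\mathbb A\to S$ by
$$\varpi(x,y)=(x,y),\qquad ye^{2\pi ix},\qquad(\sin\pi y\;e^{2\pi ix},-\cos\pi y)$$
for the annulus, the disc and the sphere respectively. The area pulls back to $\mu=\rho(y)\,dx\,dy$, where $\rho=1$, $2y$ or $\frac\pi2\sin\pi y$. Put $\nu(y)=\int_0^y\rho$.

Near a pole we use the analytic chart $\xi=ye^{2\pi ix}$, or $\xi=(1-y)e^{2\pi ix}$. If $\varphi$ is an analytic diffeomorphism fixing the pole $y=0$, then
$$\varphi(ye^{2\pi ix})=y\,v(x,y),\qquad v(x,y)=\int_0^1D\varphi(tye^{2\pi ix})\,e^{2\pi ix}\,dt\ne0 .\tag{1.1}$$
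Thus $\varphi$ lifts to the analytic map $(\frac1{2\pi}\arg v,\;y|v|)$.

In particular, a pseudo-rotation $f$ lifts to an analytic diffeomorphism $F$ of $\mathbb A$ preserving $\mu$. By Franks [Fr2], an area-preserving homeomorphism of the closed annulus with a periodic point has infinitely many interior periodic points. So $F$ has no periodic point, even on the boundary. By [Fr1], all its orbits then have the same irrational rotation number $\alpha$. We use the same letter for a map and a lift to $\mathbb R\times[0,1]$, and choose the lift of $F$ with $\alpha\in(0,1)$.

Since $\mu$ is invariant, every essential simple closed curve meets its image under each iterate of $F$. We call this the *intersection property*.

**1.2. Analytic norms.** For $0<w\le1/2$ let
$$A_w=\{(x,y)\in(\mathbb C/\mathbb Z)\times\mathbb C:\ |\operatorname{Im}x|<w,\ \operatorname{dist}(y,[0,1])<w\}.$$
We write $|u|_w$ for the supremum of $|u|$ on $A_w$, and $|u|_0$ for its supremum on $\mathbb A$. Using $|u|_w$ includes the assertion that $u$ is holomorphic on $A_w$.

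Let $L\ge2$. A function or vector field $u$ has *size* $L$ if $|u|_{1/L}\le L$. A map has size $L$ if it can be written as $\mathrm{id}+u$ with $u$ of size $L$. The size and the norms $|\cdot|_w$ of $f$ are those of $F$. A real vector field is *tangent* if its second component vanishes on $\partial\mathbb A$. All diffeomorphisms of $\mathbb A$ below have the form $\mathrm{id}+u$ with $u$ tangent.

The letters $C,c$ denote positive absolute constants that may change from line to line. By Cauchy's estimates, the derivative of a map of size $L$ has size $L^C$, and so does the composition of two diffeomorphisms of size $L$. If a diffeomorphism $h$ has size $L$ and $|(Dh)^{-1}|_0\le L$, then $h^{-1}$ has size $L^C$. Indeed, the local inverses are defined on polydiscs of radius $L^{-C}$ centered on $\mathbb A$, and they agree by analytic continuation.

**Lemma 1.1.** *Let $\varphi$ be an analytic area-preserving diffeomorphism of $S$, isotopic to the identity and fixing the poles, and let $\Phi$ be its lift.*

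(a) *If $\|\varphi\|_{C^2}\le K$, where $K\ge2$, then $|D\Phi|_0\le K^C$.*

(b) *If $\Phi$ has size $L$, then $\|\varphi\|_{C^r}\le C(r)L^{Cr}$ for $r\ge1$.*

*Proof.* (a) Since $\varphi$ preserves area, $\varphi^{-1}$ is $CK$-Lipschitz. Within distance $c/K$ of a pole use (1.1), where $|v|\ge c/K$. The other points have images at distance at least $c/K^2$ from the poles, and there $|D\varpi^{-1}|\le CK^2$.

(b) Let $\psi$ be a coordinate of the standard embedding of $S$ in $\mathbb R^3$. The function $\psi\circ\varpi\circ\Phi$ is bounded by $C$ on $A_w$, with $w=L^{-C}$. Cauchy's estimates give the claim outside the $w/4$-neighborhoods of the poles. If $\sum c_{kl}\xi^k\bar\xi^l$ is the Taylor series of $\psi\circ\varphi$ at the pole $y=0$, then
$$\psi\circ\varpi\circ\Phi=\sum_{k,l\ge0}c_{kl}\,y^{k+l}e^{2\pi i(k-l)x}.\tag{1.2}$$
Hence $|c_{kl}|\le Cw^{-k-l}$, which gives the claim near this pole. The other pole is treated in the same way. □

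**Lemma 1.2.** *If $F=HR_\alpha H^{-1}$ with $H$ an analytic diffeomorphism of $\mathbb A$, then $f$ is linearizable.*

*Proof.* The maps $\Phi^t=HR_tH^{-1}$ are limits of iterates of $F$, so they preserve $\mu$. The function $\psi\circ\varpi\circ\Phi^t$ is analytic in $(t,x,y)$. Near a pole its expansion has the form (1.2) for $t\in\mathbb Z\alpha$, and hence for all $t$. The estimate for $c_{kl}$ is uniform for $t$ in a complex strip. So $\Phi^t$ descends to an analytic area-preserving circle action $\varphi^t$ on $S$, free outside the poles, with $\varphi^\alpha=f$.

This action is analytically conjugate to $R_t$. On the annulus, $H$ is a conjugacy. On the disc or the sphere, average the metric over the action. A geodesic $\gamma$ issuing from a pole is orthogonal to the orbits. It crosses each of them once, and reaches the boundary or the other pole at some time $\ell$. The map $(x,y)\mapsto\varphi^x(\gamma(\ell y))$ induces an equivariant diffeomorphism of $S$. Near a pole it is the exponential map composed with a linear isomorphism, so it is analytic.

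In the new coordinates the invariant area is $d\tilde\nu(y)\,dx$ for some $\tilde\nu$ with $\tilde\nu(0)=0$. The change $y\mapsto\nu^{-1}(\tilde\nu(y))$ makes it standard and commutes with the rotations. Near a pole this change is an odd analytic function of the radius with non-zero derivative, so it descends to $S$. □

**1.3. Two known estimates.** The following statements are proved in [AFLXZ].

**(E1)** *Let $g$ be an orientation- and area-preserving homeomorphism of the closed disc of area $1$ whose only periodic point is the center. If its rotation number is $\beta$ mod $1$, then every topological disc of area greater than $|\beta|$ meets its image.*

**(E2)** *Let $f$ be a $C^2$ area-preserving diffeomorphism of a compact surface without hyperbolic periodic points. There are $\theta\in(0,1)$ and an integer $M>1$ such that $\log\|Df^{j_k}\|\le\theta^kj_k$ for every sequence of integers with $j_0\ge M$ and $j_k\ge M^{j_{k-1}}$.*

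Statement (E1) applies to the iterates of $F$ and to discs in the interior of $\mathbb A$, by means of the map $(x,y)\mapsto\sqrt{\nu(y)}\,e^{2\pi ix}$.

Statement (E2) applies to $f$. Its poles are not hyperbolic, because $F$ has no periodic point. Every large $j$ is the $k$-th term of an admissible sequence with $k\ge\frac12\log^*j-O(1)$. Hence there are positive constants $C_f,c_f$, depending on $f$, such that
$$\max_{0\le j\le q}\log\|Df^j\|\le C_f\,q\,e^{-c_f\log^*q}\qquad(q\ge1).\tag{1.3}$$

**1.4. Plan of the article.** We say that $F$ is *$L$-reduced at $n$* if there is a diffeomorphism $H$ of $\mathbb A$ such that $H$ and $H^{-1}$ have size $L$ and
$$|H^{-1}FH-R_\alpha|_{1/L}\le q_{n+1}^{-10}.$$
The central statement is the following one. It requires no arithmetic condition other than the one displayed.

**Proposition 1.1.** *There are absolute constants $C_0,\kappa_0$ with the following property. Suppose that $F$ has size $\Lambda$, that $q_n\le\Lambda$, and that $|DF^j|_0\le\Lambda$ for $0\le j\le q_n$. If $q_{n+1}\ge\Lambda^{\kappa_0}$, then $F$ is $(\Lambda\log q_{n+1})^{C_0}$-reduced at $n$. Moreover,*
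$$|F^{q_n}-(p_n,0)-\mathrm{id}|_0\le q_{n+1}^{-1/4}.\tag{1.4}$$

By (E1), the map $F^{q_n}$ is close to the identity, so it is very close to a Hamiltonian flow. The absence of periodic points forces all orbits of this flow to be closed, with almost the same period. We normalize the period to be about $1$. Then the oscillation of the Hamiltonian is about the total area, which is $1$. This real bound is the reason why $q_{n+1}$ enters the size of $H$ only through its logarithm.

Sections 2 and 3 contain the preparations, and Section 4 the proof of the proposition. Section 5 gives a KAM scheme that carries the reduction to the next very large partial quotient, where the proposition can be applied again. The theorems are proved in Section 6. The last section concerns the classes $\mathcal T$ and $\mathcal W$.

## 2. Preliminary lemmas

**Lemma 2.1.** *Suppose that $|u|_w\le M$ and $|u|_0\le m\le M$.*

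(a) *For $0<\tau<1$ we have $|u|_{c\tau^2w}\le m^{1-\tau}M^\tau$.*

(b) *If $u$ depends only on $y$, then $|u|_{w-\delta}\le M(m/M)^{c\delta/w}$ for $0<\delta<w$.*

*Proof.* Let $\omega$ be the harmonic measure of the slit in the unit disc slit along $[0,1)$. The square root maps this domain to a half-disc, which gives
$$\omega(\zeta)\ge\frac2\pi\arctan\frac{1-|\zeta|}{2\sqrt{|\zeta|}} .$$
Thus $\omega\ge c(1-|\zeta|)$ and $\omega\ge1-C\sqrt{|\zeta|}$. Every disc of radius $w$ centered on $[0,1]$ has a radius contained in $[0,1]$. The two constants theorem now gives (b). Applying it first in $x$ and then in $y$ gives (a). □

**Lemma 2.2.** (a) *If $F$ has size $L$ and $|DF^j|_0\le L$ for $0\le j\le q$, where $q\le L$, then all these $F^j$ have size $L^C$.*

(b) *Let $\phi^t$ be the flow of a tangent field of size $L$, and let $z\in\mathbb A$. Suppose that $|D\phi^t|\le L$ on the orbit of $z$ for $0\le t\le3$. Then $\phi^t(z')$ is holomorphic, with values in $A_{1/L}$, for $(t,z')$ in the complex $L^{-C}$-neighborhood of $[0,3]\times\{z\}$.*

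*Proof.* For $z\in\mathbb A$ put $d_j=F^j(z+\zeta)-F^j(z)$. As long as the $d_i$ are smaller than $1/(2L)$,
$$d_j=DF^j(z)\zeta+\sum_{i<j}DF^{j-1-i}(F^{i+1}z)\,r_i,\qquad|r_i|\le L^C|d_i|^2 .$$
If $|\zeta|\le L^{-C}$ with a larger $C$, induction gives $|d_j|\le2L|\zeta|$. This proves (a). For real times the proof of (b) is the same, with an integral in place of the sum. The local existence theorem then allows complex times. □

The next lemma says that a map without periodic points has almost no twist.

**Lemma 2.3.** *Let $G:\mathbb A\to\mathbb T\times\mathbb R$ have the form $G(x,y)=(x+a(y),y)+r(x,y)$, where $|a'|,|a''|\le M$, $M\ge1$, and $\|r\|_{C^1}\le\eta$. Suppose that $G$ has no periodic orbit. Suppose also that $G^k\Gamma$ meets $\Gamma$ whenever $\Gamma$ is the graph of a continuous function $\mathbb T\to(0,1)$ and $\Gamma,G\Gamma,\dots,G^k\Gamma$ lie in $\mathbb A$. Then $|a'|\le CM^2\eta^{1/10}$.*

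*Proof.* Put $s=\max|a'|/M$, and suppose that $\eta<cs^{10}M^{-4}$ with $c$ small. There is an interval $J\subset[0,1]$ of length $s/2$ on which $|a'|\ge s/2$. Let $k=\lceil12/s^2\rceil$. The middle third of $J$ contains a point $y_1$ with $ka(y_1)=l\in\mathbb Z$. Let $J'=[y_1-s/12,\,y_1+s/12]$.

Orbits starting in $\mathbb T\times J'$ stay in $\mathbb T\times J$ for $k$ steps. Along such an orbit, $DG$ differs by at most $CkM\eta$ from the constant unipotent matrix with upper right entry $a'(y)$. So on $\mathbb T\times J'$ the $C^1$ distance from $G^k$ to $(x+ka(y),y)$ is at most $C(kM)^4\eta\le s^2/100$.

It follows that the first coordinate of $G^k(x,y)-(x+l,y)$ is strictly monotone in $y\in J'$ and changes sign. Its zero set is a graph $\Gamma$, whose points are moved vertically by $G^k$. A point of $\Gamma\cap G^k\Gamma$ is therefore periodic. This contradiction shows that $s^{10}\le CM^4\eta$. □

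**Corollary 2.1.** *Suppose that $F$ is conjugate to $R_\alpha+Z(y)+r(x,y)$, where $Z$ and $r$ have size $L$ and $|r|_0\le\eta\le1$. Then $|Z|_0\le L^C\eta^{1/20}$.*

*Proof.* Horizontal circles meet their images, so $|Z_2|_0\le\eta$. The rotation number on $y=0$ is $\alpha$, so $|Z_1(0)|\le\eta$. By Lemma 2.1(a), the $C^1$ norm of $(0,Z_2)+r$ is at most $L^C\eta^{1/2}$. Lemma 2.3 now bounds $Z_1'$. □

## 3. Hamiltonian vector fields

An analytic tangent field $X$ is called *Hamiltonian* if $\operatorname{div}(\rho X)=0$. Its flow $\phi_X^t$ preserves $\mu$ and the function
$$E(x,y)=\int_0^y\rho(s)X_1(x,s)\,ds .$$
We have $\nabla E=\rho X^\perp$, where $X^\perp=(-X_2,X_1)$.

**Lemma 3.1.** *For every integer $m\ge1$ there is $c(m)>0$ with the following property. Let $g$ be a diffeomorphism of $\mathbb A$ preserving $\mu$, with $|g-\mathrm{id}|_w\le\varepsilon\le c(m)w^6$. Then there is a Hamiltonian field $Y$ such that $|Y|_{w/2}\le2\varepsilon$ and $|g-\phi_Y^1|_{w/2}\le\varepsilon^m$.*

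*Proof.* For a tangent field $V$ put $D=\operatorname{div}(\rho V)$ and $e(x)=\int_0^1\rho V_1\,dy$, so that $e'=\int_0^1D\,dy$. Define
$$\Pi V=V-\Big(e-\int_{\mathbb T}e,\ \ \frac1\rho\int_0^y(D-\rho e')\,ds\Big).$$
The last integral vanishes at $y=0$ and $y=1$. It vanishes to second order where $\rho=0$, because $D=0$ there. Hence $\Pi V$ is holomorphic and tangent, and $\operatorname{div}(\rho\,\Pi V)=0$.

Let $\delta=w/(100m)$. Each estimate below holds after the width is reduced by at most $3\delta$. If $\mathrm{id}+V$ preserves $\mu$, then $\rho(y+V_2)\det(I+DV)=\rho(y)$, so $|D|\le C\delta^{-2}|V|^2$. By the maximum principle, division by $\rho$ costs at most a factor $C/w$. Thus $|\Pi V-V|\le C\delta^{-3}|V|^2$.

Put $Y_0=0$. Define $V_k$ by $g=\phi^1_{Y_k}\circ(\mathrm{id}+V_k)$, and put $Y_{k+1}=Y_k+\Pi V_k$. As long as $|Y_k|\le2\varepsilon$ and $|V_k|\le\varepsilon$, both $g$ and $\phi^1_{Y_{k+1}}$ differ from $\phi^1_{Y_k}+V_k$ by at most $C\delta^{-3}\varepsilon|V_k|$. Therefore
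$$|V_{k+1}|\le C\delta^{-3}\varepsilon|V_k|\le\varepsilon^{1/2}|V_k| .$$
The two bounds persist, and $Y=Y_{2m}$ has the required properties. □

We say that a point $z$ *closes up* for $X$ if the lifted flow satisfies $\phi_X^T(z)=z+(1,0)$ for some $T\in(0,2]$. This $T$ is unique and is the minimal period of $z$ in $\mathbb A$. The set of points that close up is closed, and $T$ is continuous on it.

**Lemma 3.2.** *There is an absolute constant $C_1$ with the following property. Let $X$ be a Hamiltonian field of size $L$ with $X_1\ge1/L$ on $\partial\mathbb A$. Suppose that some continuous field without zeros on $\mathbb A$ is uniformly $L^{-C_1}$-close to $X$. Then $|X|\ge L^{-C_1}$ at every point that closes up.*

*Proof.* Put $s=L^{-C_1/4}$. We choose $C_1$ large compared with the constants $C$ below. Suppose that $z$ closes up and $|X(z)|<s^4$. Then $z$ is at distance at least $L^{-C}$ from $\partial\mathbb A$. The matrix $B=DX(z)$ has trace $-\rho'X_2/\rho$, so $|\operatorname{tr}B|\le s$.

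Suppose first that $|\det B|\ge s$. On the circle $|\zeta|=s^2$ we have
$$|B\zeta|\ge L^{-C}s^3,\qquad|X(z+\zeta)-B\zeta|\le L^Cs^4 .$$
So every field that is $s^4$-close to $X$ has non-zero index along this circle, contrary to the assumption.

Suppose now that $|\det B|<s$. Both eigenvalues of $B$ have modulus at most $1$. Putting $B$ in triangular form by a unitary matrix, we get $|e^{tB}|\le L^C$ for $0\le t\le2$. By variation of constants, $\zeta(t)=\phi_X^t(z)-z$ satisfies
$$|\zeta(t)|\le L^C\Big(s^4+\max_{[0,t]}|\zeta|^2\Big).$$
By continuity, $|\zeta(t)|\le2L^Cs^4<1$ on $[0,2]$. So $z$ does not close up. □

Let $\gamma$ be the solution of $\gamma'=X^\perp(\gamma)$ with $\gamma(0)=(0,0)$. Let $\ell$ be the supremum of the numbers $s$ such that all points of $\gamma([0,s])$ lie in $\mathbb A$ and close up. Denote the period of $\gamma(s)$ by $T(s)$.

**Lemma 3.3.** *Let $X$ be as in Lemma 3.2, and suppose that the orbit $y=0$ has period at most $3/2$. Then $L^{-C}\le\ell\le L^C$. Either $T(\ell)=2$ or $\gamma(\ell)$ lies on the circle $y=1$. The map*
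$$H(x,y)=\phi_X^{\,xT(\ell y)}\big(\gamma(\ell y)\big)$$
*is an embedding of $\mathbb A$ into $\mathbb A$. Both $H$ and the function $T(\ell y)$ have size $L^C$, and $|(DH)^{-1}|_0\le L^C$.*

*Proof.* There are collars of width $L^{-C}$ along the two boundary circles in which $X_1\ge1/(2L)$. The curve $\gamma$ crosses each of them at most once, in time at most $2L$. Outside the collars, Lemma 3.2 gives $(E\circ\gamma)'=\rho|X|^2\ge L^{-C}$ on $[0,\ell)$. Since $|E|_0\le L$, we get $\ell\le L^C$. The point $\gamma(\ell)$ also closes up.

The function $E$ is strictly increasing along $\gamma$, so the local return map to this transversal is the identity. If $T(\ell)<2$ and $\gamma(\ell)$ is not on $y=1$, the points $\gamma(s)$ therefore close up for $s$ slightly larger than $\ell$. This proves the alternative. Monotonicity of $E\circ\gamma$ also shows that $H$ is injective.

We now bound $D\phi_X^t$. In the lower collar, $\nu(y)/(2L)\le E\le L\nu(y)$. So an orbit that comes within $L^{-C}$ of $y=0$, for a suitable $C$, stays in the collar, and $\nu(y)$ varies along it by a factor at most $2L^2$. The upper collar is treated in the same way. Hence along any interior orbit the distance to each boundary circle varies by a factor at most $L^C$. Since $\det D\phi_X^t=\rho/(\rho\circ\phi_X^t)$, we obtain
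$$L^{-C}\le\det D\phi_X^t\le L^C .$$
By continuity this holds on the boundary too.

On an orbit that closes up, write $D\phi_X^t\,X^\perp=a(t)X^\perp+b(t)X$, and recall that $D\phi^t_X$ preserves $X$. The determinant bound and Lemma 3.2 give $|a|\le L^C$. The variational equation reads
$$a'X^\perp+b'X=a\big(DX\,X^\perp-(DX\,X)^\perp\big),$$
so $|b'|\le L^C$. Thus $|D\phi_X^t|\le L^C$ on these orbits for $0\le t\le3$.

By Lemma 2.2(b), $\phi_X^t(\gamma(s))$ is holomorphic and bounded by $L^C$ on the $L^{-C}$-neighborhood of $[0,3]\times[0,\ell]$. Near $s_0\in[0,\ell]$, the period solves the equation
$$\big\langle\phi_X^T(\gamma(s))-\gamma(s)-(1,0),\;X(\gamma(s_0))\big\rangle=0 .$$
The $T$-derivative of the left side at $(T(s_0),s_0)$ is $|X|^2\ge L^{-C}$. By the implicit function theorem, $T$ is holomorphic and bounded on the $L^{-C}$-neighborhood of $[0,\ell]$. This gives the sizes of $T(\ell y)$ and $H$.

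In particular $|T'|\le L^C$, so either case of the alternative implies $\ell\ge L^{-C}$. Finally, $T\ge1/L$ and
$$\det DH=T\,\ell\,|X(\gamma)|^2\det D\phi_X^{xT}\ge L^{-C}.\tag{3.1}$$
This bounds $(DH)^{-1}$. □

## 4. One large partial quotient

*Proof of Proposition 1.1.* Put
$$Q=q_{n+1},\qquad\beta=q_n\alpha-p_n,\qquad g=F^{q_n}-(p_n,0).$$
Then $g$ has rotation number $\beta$, and $1/(2Q)\le|\beta|\le1/Q$. We shall choose a large absolute integer $m$, and then $\kappa_0$ large in terms of $m$. The constants $C$ depend on neither of them. Note that $Q\ge2^{\kappa_0}$ and $\Lambda\le Q^{1/\kappa_0}$.

*Step 1. The map $g$ is close to the identity.* For $z\in\mathbb A$ and $r<1/2$, the interior points within distance $r$ of $z$ form a disc of measure at least $cr^3$. By (E1) with $r=CQ^{-1/3}$, the distance from $z$ to $g(z)$ in $\mathbb A$ is at most $C\Lambda Q^{-1/3}$. So the lift $g-\mathrm{id}$ is this close to a constant vector $(k,0)$, $k\in\mathbb Z$. Since $\beta$ is small, $k=0$.

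By Lemma 2.2(a), $g$ has size $\Lambda^C$. Lemma 2.1(a) with $\tau=1/10$ gives
$$|g-\mathrm{id}|_{2w}\le Q^{-1/4},\qquad w=\Lambda^{-C}.$$
This proves (1.4). By Lemma 3.1 there is a Hamiltonian field $Y$ with
$$|Y|_w\le2Q^{-1/4},\qquad|g-\phi_Y^1|_w\le Q^{-m}.\tag{4.1}$$
Put $X=Y/\beta$. Then $|X|_w\le Q$.

*Step 2. The field $X$ satisfies the assumptions of Lemma 3.3 with $L=Q^2$.* On $\mathbb A$ we have $\phi_Y^1-\mathrm{id}=MY$, where the matrix $M=\int_0^1D\phi_Y^t\,dt$ is within $1/2$ of the identity. The field $\beta^{-1}M^{-1}(g-\mathrm{id})$ has no zeros, because $F$ has no periodic points. By (4.1) it is $4Q^{1-m}$-close to $X$.

On a boundary circle, $g(x)=x+u(x)$, where $u$ has the sign of $\beta$ and $|u''|\le1$. Hence $u'^2\le2|u|$, and $\sqrt{|u|}$ is $1$-Lipschitz. If $|u(x_0)|=\delta$, then $|u|\le4\delta$ within distance $\sqrt\delta$ of $x_0$. The orbit of $x_0$ needs at least $1/(4\sqrt\delta)$ steps to leave this interval. On the other hand, every point moves by more than $1$ in $4Q$ steps. So $\delta\ge cQ^{-2}$. By (4.1), $X_1\ge Q^{-2}$ on $\partial\mathbb A$.

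Parametrize the circle $y=0$ by the time of $X$ divided by $T(0)$. In this coordinate $\phi_Y^1$ is the rotation by $\beta/T(0)$, and $g$ is $Q^{C-m}$-close to it. Comparing rotation numbers, we get
$$|T(0)-1|\le Q^{C-m}.\tag{4.2}$$

*Step 3. All orbits of $X$ close up, with almost the same period.* Let $\ell$ and $H$ be given by Lemma 3.3. By construction,
$$\phi_Y^1\circ H(x,y)=H\big(x+\beta/T(\ell y),\,y\big).$$
By (4.1) and the inverse function theorem, there is a map
$$G(x,y)=\big(x+\beta/T(\ell y),\,y\big)+r(x,y),\qquad|r|_{Q^{-C}}\le Q^{C-m},$$
such that $H\circ G=g\circ H$. Since $H$ embeds $\mathbb A$ into $\mathbb A$, the map $G$ has no periodic orbit in $\mathbb A$, and it has the intersection property required in Lemma 2.3. That lemma and (4.2) give
$$|T(s)-1|\le Q^{C-m/10}\qquad(0\le s\le\ell).$$
In particular $T(\ell)<2$. So $\gamma(\ell)$ lies on $y=1$, and $H$ is a diffeomorphism of $\mathbb A$. Moreover,
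$$|H^{-1}gH-R_\beta|_0\le Q^{C-m/10}.\tag{4.3}$$

*Step 4. The size of $H$ is in fact logarithmic in $Q$.* By the equality in (3.1), $H^*\mu=T\,dx\,d(E\circ H)$. The total measure is $1$, we have $T\ge1/2$, and $E$ increases along $\gamma$. Therefore
$$0\le E\le2\quad\text{on }\mathbb A .$$
Also $|E|_w\le CQ$. Lemma 2.1(a) with $\tau=1/\log Q$ shows that $|E|\le C$ on the domain of width $cw/(\log Q)^2$. Hence $X$ has size $K^C$, where $K=\Lambda\log Q$.

On a boundary circle, $X_1>0$ and $\int dx/X_1\le2$. As in Step 2, $\sqrt{X_1}$ is $K^C$-Lipschitz there. It follows that $X_1\ge K^{-C}$ on $\partial\mathbb A$. By Step 3, $X$ itself has no zeros. So Lemma 3.3 applies again, now with $L=K^C$. The map $H$ depends only on $X$. We conclude that $H$ and $H^{-1}$ have size $K^C$.

*Step 5. Passing from $g$ to $F$.* Write $H^{-1}FH=R_\alpha+P$. The field $P$ has size $L'=K^C\le Q^{1/2}$. Since $F$ commutes with $g$, (4.3) gives
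$$|P\circ R_\beta-P|_0\le Q^{C-m/10}.$$
Expand $P=\sum P_k(y)e^{2\pi ikx}$. For $0<|k|\le Q/2$ we have $|e^{2\pi ik\beta}-1|\ge2/Q$. For $|k|>Q/2$ we use $|P_k|\le L'e^{-2\pi|k|/L'}$. Together these give $|P-P_0|_0\le Q^{C-m/10}$.

By Corollary 2.1, $|P|_0\le Q^{C-m/200}$. By Lemma 2.1(a) with $\tau=1/2$,
$$|P|_{c/L'}\le Q^{C-m/400}\le Q^{-10}$$
if $m$ is large enough. □

## 5. Between two large partial quotients

For an integer $N\ge2$ let $\Psi(N)$ be the smallest denominator $q_k\ge N$. Then $|e^{2\pi ij\alpha}-1|\ge2/\Psi(N)$ for $0<|j|<N$.

Corollary 2.1 controls the twist only on the real annulus. To extend this control to almost the whole complex domain, we normalize to a very high order at each scale.

**Lemma 5.1.** *There are absolute constants $C_2,N_0$ with the following property. Let $N\ge N_0$, $\delta=C_2N^{-1}\log\Psi(2N)$ and $4\delta\le w\le1/2$. Let $F_0$ be conjugate to $F$, with $|F_0-R_\alpha|_w\le\Psi(N)^{-10}$. Then there is a diffeomorphism $h$ of $\mathbb A$ such that*
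$$|h-\mathrm{id}|_{w-\delta}\le N^{-7},\qquad|h^{-1}F_0h-R_\alpha|_{w-2\delta}\le\Psi(2N)^{-10}.$$

*Proof.* Put $\Psi=\Psi(N)$, $\varepsilon=\Psi^{-10}$ and $\sigma=\delta/(4N)\ge N^{-2}$. For a field $P$ let $P^\flat$ be the sum of its Fourier modes in $x$ with $0<|k|<N$.

We construct conjugates $F_j=R_\alpha+Z_j+P_j$ of $F_0$, for $0\le j\le N$. The fields $Z_j,P_j$ are tangent, and on the domain of width $w-4j\sigma$ they satisfy
$$Z_j^\flat=0,\qquad|Z_j|\le6N\varepsilon,\qquad|P_j|\le\varepsilon e^{-j}.$$
Start with $Z_0=0$. Given $F_j$, solve $u\circ R_\alpha-u=P_j^\flat$ by Fourier series. The solution is tangent, and $|u|\le N\Psi|P_j|$. So $h_j=\mathrm{id}+u$ is a diffeomorphism of $\mathbb A$. Put
$$F_{j+1}=h_j^{-1}F_jh_j,\qquad Z_{j+1}=Z_j+P_j-P_j^\flat .$$
Then $|Z_{j+1}|\le3N\sum_{i\le j}|P_i|\le6N\varepsilon$. The first order terms of $F_j\circ h_j$ and $h_j\circ(R_\alpha+Z_{j+1})$ coincide. By Cauchy's estimates, after a loss of $4\sigma$ in the width,
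$$|P_{j+1}|\le C\sigma^{-1}N\varepsilon|u|\le CN^4\Psi\varepsilon|P_j|\le e^{-1}|P_j| .$$
This completes the induction. The map $h=h_0\circ\dots\circ h_{N-1}$ satisfies $|h-\mathrm{id}|_{w-\delta}\le2N\Psi\varepsilon\le N^{-7}$.

Let $Z(y)$ be the mean of $Z_N$ in $x$, and write $F_N=R_\alpha+Z+r$. The field $r$ is the sum of $P_N$ and the modes of $Z_N$ with $|k|\ge N$. Since $|Z_N|_{w-\delta}\le1$, we have
$$|r|_0\le CNe^{-Nw/2},\qquad|r|_{w-2\delta}\le CNe^{-N\delta}.$$
Note that $Nw\ge4C_2\log N$. If $C_2$ is large, Corollary 2.1 gives
$$|Z|_0\le N^Ce^{-Nw/40}\le e^{-Nw/80}.$$
By Lemma 2.1(b), $|Z|_{w-2\delta}\le e^{-cN\delta}$. Hence $|F_N-R_\alpha|_{w-2\delta}\le CNe^{-cN\delta}$, which is at most $\Psi(2N)^{-10}$ if $C_2$ is large. □

**Proposition 5.1.** *There is an absolute constant $C_3$ with the following property. Suppose that $F$ is $L$-reduced at $n$, where $q_{n+1}\ge\max(C_3,L^4)$. Let $n<m\le\infty$, and suppose that*
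$$\sum_{n<k<m}b_k\le\frac1{C_3L}.$$
*If $m=\infty$, then $f$ is linearizable. If $m<\infty$, then $F^j$ has size $L^C$ for $0\le j\le q_m$.*

*Proof.* Start with $H^{-1}FH$ and $w=1/L$. Apply Lemma 5.1 successively with $N=2^iq_{n+1}$, $i=0,1,\dots$, as long as $2N\le q_m$. The steps with $q_k<2N\le q_{k+1}$ reduce the width by at most $8C_2b_k$ in total, and only indices $n<k<m$ occur. If $C_3\ge32C_2$, the width stays above $3w/4$ and all the steps are allowed.

The sum of the displacements of the conjugacies is at most $2q_{n+1}^{-7}$, which is much smaller than $w$. So their composition $h$, finite or infinite, is defined on $A_{w/2}$ and is $C^1$-close to the identity there.

If $m=\infty$, then $Hh$ conjugates $R_\alpha$ to $F$, and Lemma 1.2 applies. If $m<\infty$, the map $\tilde F=(Hh)^{-1}F(Hh)$ satisfies $|\tilde F-R_\alpha|_{w/2}\le(q_m/2)^{-10}$. Hence $|\tilde F^j-R_{j\alpha}|_{w/4}\le w/4$ for $0\le j\le q_m$. Conjugating back gives the claim. □

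## 6. Linearization and growth of derivatives

Call an index $k$ *large* if $q_{k+1}\ge e^{\sqrt{q_k}}$, that is, if $b_k\ge q_k^{-1/2}$. Since $q_{k+2}\ge2q_k$,
$$\sum_{k>n,\ k\text{ not large}}b_k\le Cq_{n+1}^{-1/2}.\tag{6.1}$$

**Lemma 6.1.** *There are absolute constants $C_4,Q_0$ with the following property. Suppose that $F$ is $L$-reduced at $n$, with $q_{n+1}\ge\max(Q_0,L^4)$, and that $f$ is not linearizable. Then there are infinitely many large indices $n_1<n_2<\cdots$ greater than $n$. With $L_i=(\log q_{n_i+1})^{C_4}$, the following hold:*

(a) *$F$ is $L_i$-reduced at $n_i$, and (1.4) holds at $n_i$;*

(b) *$F^j$ has size $L_i^C$ for $0\le j\le q_{n_{i+1}}$;*

(c) *$\alpha\notin\mathcal T$.*

*Proof.* Let $m$ be the first large index after $n$, or $\infty$ if there is none. By (6.1), Proposition 5.1 applies if $Q_0$ is large. So $m<\infty$, and $F^j$ has size $L^C$ for $0\le j\le q_m$.

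Since $L\le q_m$, we can take $\Lambda=q_m^C$ in Proposition 1.1 at the index $m$. Its remaining assumption holds because $q_{m+1}\ge e^{\sqrt{q_m}}$ and $q_m\ge Q_0$. As $q_m\le(\log q_{m+1})^2$, the map $F$ is $(\log q_{m+1})^{C_4}$-reduced at $m$. Moreover $(\log q_{m+1})^{4C_4}\le q_{m+1}$. So the assumptions of the lemma hold at $m$, and (a) and (b) follow by induction.

Suppose that $\alpha\in\mathcal T$. Choose $k>n_1$ with $B_k\le(\log q_k)^{-C_4-1}$, and let $n_i<k\le n_{i+1}$. Since $q_k\ge q_{n_i+1}\ge Q_0$, estimate (6.1) gives
$$\sum_{j>n_i}b_j\le Cq_{n_i+1}^{-1/2}+(\log q_{n_i+1})^{-C_4-1}\le\frac1{C_3L_i}.$$
By Proposition 5.1, $f$ is linearizable. This contradiction proves (c). □

**Lemma 6.2.** *If $\kappa$ is a sufficiently large absolute constant, then (0.1) implies that $F$ is $L'$-reduced at $n$ for some $L'$ with $q_{n+1}\ge\max(Q_0,L'^4)$. If $\alpha\in\mathcal W$, then (0.1) holds for infinitely many $n$.*

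*Proof.* Let $K$ be the expression in parentheses in (0.1). By Lemma 1.1(b) and the chain rule, $\|f^j\|_{C^2}\le K^C$ for $0\le j\le q_n$. By Lemma 1.1(a), we can take $\Lambda=K^C$ in Proposition 1.1. This gives the first claim.

By (1.3), $\log K=O(q_ne^{-c_f\log^*q_n})$. The second claim follows from the definition of $\mathcal W$ with $\varepsilon=c_f/2$. □

*Proof of Theorems A and C.* Combine Lemma 6.2 with Lemma 6.1(c). □

*Proof of Theorem B.* We may assume that $f$ is not linearizable. By Lemma 6.2, Lemma 6.1 applies. By Lemma 1.1(b), it suffices to show that $F^j$ has size $(\log j)^C$ for large $j$.

Choose $i\ge2$ with $q_{n_i}<j\le q_{n_{i+1}}$. Put $q=q_{n_i}$ and $Q=q_{n_i+1}$. If $j\ge Q^{1/8}$, then $L_i\le(\log j)^C$, and Lemma 6.1(b) gives the claim.

Suppose that $j<Q^{1/8}$, and write $j=kq+l$ with $0\le l<q$. By Lemma 6.1(b) for $i-1$, the maps $F^l$ and $g=F^q-(p_{n_i},0)$ have size $K=(\log q)^C$. By (1.4) and Lemma 2.1(a), we have $|g-\mathrm{id}|_{c/K}\le Q^{-1/5}$. Since $Q\ge e^{\sqrt q}$, we have $kQ^{-1/5}\le c/(2K)$ for large $j$. Therefore $g^k$ has size $CK$, and $F^j$ has size $K^C\le(\log j)^C$. □

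*Proof of Corollary D.* By Lemma 1.1(b), a pseudo-rotation of size $L$ satisfies $\|Df^j\|\le L^{Cj}$.

(i) We may assume that $p/q$ is in lowest terms. If $\kappa'$ is large, it is a convergent $p_n/q_n$, and $q_{n+1}\ge L^{\kappa'q}/(2q)$. This implies (0.1).

(ii) Put $L=1/w$. For small $\varepsilon$ the map $F$ has size $L$, and $|F-R_\alpha|_w\le2\varepsilon$. Let $n$ be the last index with $q_n\le\max(Q_0,L^4)$. If $q_{n+1}$ exceeds a constant $Q_1$ depending only on $L$, then (0.1) holds. Otherwise, provided that $2\varepsilon\le Q_1^{-10}$, the map $F$ is $L$-reduced at $n$ with $H=\mathrm{id}$, and Lemma 6.1(c) applies. □

## 7. The arithmetic conditions

**Lemma 7.1.** *Every non-Brjuno number lies in $\mathcal W$. The set $\mathcal T\cap\mathcal W$ is uncountable in every interval.*

*Proof.* Let $\alpha\notin\mathcal W$, so that $b_n\le e^{-\varepsilon\log^*q_n}$ for some $\varepsilon>0$ and all but finitely many $n$. The large indices $m_1<m_2<\cdots$ eventually satisfy $q_{m_{i+2}}\ge e^{q_{m_i}}$. Hence $\log^*q_{m_i}\ge i/2-O(1)$, and $\sum_ib_{m_i}<\infty$. By (6.1), $\alpha$ is a Brjuno number.

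For the second claim, fix any initial block of partial quotients. Choose indices $n_1<n_2<\cdots$ inductively, with $n_1$ far beyond this block. For $n=n_i$, choose the next partial quotient so that
$$1/\log^*q_n\le b_n\le2/\log^*q_n .$$
There are at least two choices. Let all the other partial quotients be $1$, and take $n_{i+1}$ so large that $\log^*q_{n_{i+1}}\ge q_{n_i+1}$. Then $\alpha\in\mathcal W$. For $k=n_i+1$ we have $B_k\le Cq_k^{-1}\log q_k$, so $\alpha\in\mathcal T$. □

Diophantine numbers lie in $\mathcal T$, since for them $B_k=O(q_k^{-1}\log q_k)$. We finish by checking the inclusion $\mathcal H\subset\mathcal T$, which was not used above.

Put $\alpha_0=\{\alpha\}$, $\alpha_{k+1}=\{1/\alpha_k\}$ and $l_k=\log(1/\alpha_k)$. Let
$$D_k=l_k+\alpha_kl_{k+1}+\alpha_k\alpha_{k+1}l_{k+2}+\cdots .$$
Given $n$, put $r_n=0$ and
$$r_{k+1}=e^{r_k}\ \text{ if }r_k\le l_k,\qquad r_{k+1}=\alpha_k^{-1}(r_k-l_k+1)\ \text{ if }r_k\ge l_k .$$
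By definition [Y], a Brjuno number lies in $\mathcal H$ if for every $n$ there is $k\ge n$ with $r_k\ge D_k$.

**Lemma 7.2.** *If $\alpha\in\mathcal H$, then $B_k\le Cq_k^{-1/2}$ for infinitely many $k$. In particular, $\mathcal H\subset\mathcal T$.*

*Proof.* The product $\alpha_0\cdots\alpha_{k-1}$ lies between $1/(2q_k)$ and $1/q_k$, and $q_{k+1}\le2q_k/\alpha_k$. Hence $B_k\le C(D_k+\log q_k)/q_k$. So it suffices to exclude that $D_k>q_k^{1/2}$ for all $k\ge n$, where $n$ may be taken large.

Assume this, and put $s_k=1+\alpha_k+\alpha_k\alpha_{k+1}+\cdots\le4$. We show by induction that $D_k\ge4(r_k+s_k)$ for all $k\ge n$, which contradicts $\alpha\in\mathcal H$. The inequality holds for $k=n$. For the inductive step, use $\alpha_kD_{k+1}=D_k-l_k$ and $\alpha_ks_{k+1}=s_k-1$.

* If $r_k\ge l_k$, then $\alpha_k(D_{k+1}-4r_{k+1}-4s_{k+1})=D_k-4r_k-4s_k+3l_k\ge0$.
* If $l_k/4\le r_k<l_k$, then $D_{k+1}\ge4s_k/\alpha_k=4(\alpha_k^{-1}+s_{k+1})$, and $r_{k+1}\le\alpha_k^{-1}$.
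* If $r_k<l_k/4$, then $r_{k+1}\le(2q_{k+1})^{1/4}$, and the inequality follows from $D_{k+1}>q_{k+1}^{1/2}$. □
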